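\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fL}{\mathfrak L}
\newcommand{\lql}{\overline{\Q}_\ell}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\GSpin}{GSpin}
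\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\simil}{sim}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\vol}{vol}

\title[Spin Galois representations over imaginary quadratic fields]{Galois representations for $\GSp_{2n}$ over imaginary quadratic fields: the tensor product with the conjugate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal representation of $\GSp_{2n}$ over an imaginary quadratic field, with cuspidal transfer to $\GL_{2n+1}$. For almost all $\ell$ we construct the $\GSpin_{4n+2}$-valued $\ell$-adic Galois representation predicted for the pair formed by $\pi$ and its Galois conjugate $\pi^c$. In particular the degree $4^n$ Euler product of $\spin(\pi)\otimes\spin(\pi^c)$ comes from a Galois representation. The rank is arbitrary, and there is no hypothesis at any finite place. The proof uses automorphic induction for similitude groups and the higher coherent cohomology of Siegel varieties of genus $2n+1$.
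\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For a number field $L$ let $\Gamma_L$ be its absolute Galois group. The dual group of $\GSp_{2n}$ is $\GSpin_{2n+1}$, and we write $s(\pi_w)$ for the Satake parameter of an unramified representation $\pi_w$. The conjecture of Buzzard and Gee \cite{BG} contains the following statement.

\begin{conjecture}\label{conj}
Let $\pi$ be an $L$-algebraic cuspidal automorphic representation of $\GSp_{2n}(\A_L)$. For every prime $\ell$ and every $\iota\colon\C\simeq\lql$ there is a continuous homomorphism $\rho\colon\Gamma_L\to\GSpin_{2n+1}(\lql)$ such that $\rho(\Frob_w)_{\rm ss}$ is conjugate to $\iota s(\pi_w)$ for almost all $w$.
\end{conjecture}

Kret and Shin proved this when $L$ is totally real and $\pi$ is cohomological up to twist with a Steinberg component \cite{KS1}. They then proved an analogue for $\GSO_{2n}$ \cite{KS2}. Ta\"ibi treated Siegel eigenforms of level one \cite{Tai}. These works find the spin representation in the \'etale cohomology of a Shimura variety.

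Over an imaginary quadratic field $K$ the group $\GSp_{2n}$ has no Shimura variety. If $\pi$ is regular, one can still transfer it to $\GL_{2n+1}$ and apply \cite{HLTT,Sch}. The resulting Galois representation only sees $s(\pi_w)$ modulo the centre of $\GSpin_{2n+1}$. Even with the central character of $\pi$, a sign is lost at every place, and the problem is to control these signs. For $n\le2$ there is a way around this, since the spin representation gives a regular algebraic representation of $\GL_2$ or $\GL_4$. For $n=3$ and sufficiently regular weights, the spin lifting of Chenevier and Gan \cite{CG} can play the same role. We know of no earlier result on the signs when $n\ge4$.

This paper determines the product of the signs at each pair of conjugate places. Let $n\ge1$, and write $\bar w$ for the conjugate of a place $w$ of $K$. The orthogonal sum of two quadratic spaces gives a homomorphism
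\[
j\colon\GSpin_{2n+1}\times\GSpin_{2n+1}\to\GSpin_{4n+2},
\]
along which each half-spin representation pulls back to $\spin\boxtimes\spin$. We impose two conditions on a cuspidal automorphic representation $\pi$ of $\GSp_{2n}(\A_K)$.
\begin{itemize}[leftmargin=1in]
\item[\textbf{(L-reg)}] $\pi$ is $L$-algebraic and its infinitesimal character is regular.
\item[\textbf{(cusp)}] The transfer $\Pi$ of $\pi$ to $\GL_{2n+1}(\A_K)$ is cuspidal.
\end{itemize}

\begin{thmx}\label{thm:A}
Suppose that $\pi$ satisfies (L-reg) and (cusp). For all but finitely many primes $\ell$, and every $\iota\colon\C\simeq\lql$, there is a continuous semisimple homomorphism
\[
\rho_{\pi,\pi^c}\colon\Gamma_K\to\GSpin_{4n+2}(\lql),
\]
unramified almost everywhere, such that for almost all $w$
\[
\rho_{\pi,\pi^c}(\Frob_w)_{\rm ss}\quad\text{is conjugate to}\quad\iota j\big(s(\pi_w),s(\pi_{\bar w})\big).
\]
In particular there is a $4^n$-dimensional representation of $\Gamma_K$ in which $\Frob_w$ has the characteristic polynomial of $\iota(\spin s(\pi_w)\otimes\spin s(\pi_{\bar w}))$ for almost all $w$.
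\end{thmx}

\begin{remark}
Like \cite{KS1,KS2}, we use Arthur's classification \cite{Ar}. We also use Xu's work on similitude groups \cite{Xu} and the stabilized twisted trace formula \cite{MW}. Our results therefore share the dependence of these works on the twisted weighted fundamental lemma.
\end{remark}

Here is the consequence for the signs. Let $r_\Pi\colon\Gamma_K\to\GL_{2n+1}(\lql)$ be the semisimple representation of \cite{HLTT,Sch}, normalized to match the Satake parameters of $\Pi$. It is self-dual of determinant one. If it is orthogonal, which is automatic when it is irreducible, then it lifts to $\GSpin_{2n+1}$ by Tate's theorem; see \cite{Pa}.

\begin{thmx}\label{thm:B}
Let $\pi,\ell,\iota$ be as in Theorem~\ref{thm:A}. Suppose that $r_\Pi$ is orthogonal, and let $\tilde r\colon\Gamma_K\to\GSpin_{2n+1}(\lql)$ be a continuous lift, unramified almost everywhere. There is a continuous character $\psi$ of $\Gamma_K$ with the following property. For almost every place $w\ne\bar w$ there are $\varepsilon,\varepsilon'\in\lql^\times$ such that
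\[
\tilde r(\Frob_w)_{\rm ss}\sim\varepsilon\,\iota s(\pi_w),\qquad
\tilde r(\Frob_{\bar w})_{\rm ss}\sim\varepsilon'\,\iota s(\pi_{\bar w}),\qquad
\varepsilon\varepsilon'=\psi(\Frob_w).
\]
\end{thmx}

These theorems fall short of Conjecture~\ref{conj} over $K$. The conjecture requires $\varepsilon$ itself to be given by a character, and we have not been able to prove this. The kernel of $j$ contains $(-1,-1)$, so our construction cannot detect a simultaneous change of sign at $w$ and $\bar w$.

We now outline the proof in the main case $\Pi\not\simeq\Pi^c$. Put $g=2n+1$, and let $\chi_K$ be the quadratic character of $K/\Q$. The isobaric sum $\AI_{K/\Q}(\Pi)\boxplus\chi_K$ is a parameter for $\Sp_{2g}$ over $\Q$. Its infinitesimal character $(a_1,a_1,\dots,a_n,a_n,0)$ is singular along $n+1$ walls. These walls are mutually orthogonal, so the generic member of the archimedean packet is a non-degenerate limit of discrete series. This gives a cuspidal representation $\Sigma$ of $\GSp_{2g}(\A_\Q)$ which occurs in coherent cohomology.

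The idea of inducing to $\Q$ and landing on a limit of discrete series comes from the work of Harris, Soudry and Taylor on $\GL_2$ \cite{HST,Ta}, continued in \cite{BH,Mok}. They induce the two-dimensional spin parameter. Since no such lifting is known in higher rank, we induce the standard parameter and recover spin information afterwards.

Two things then have to be done. The first is to attach a $\GSpin_{2g+1}$-valued Galois representation to $\Sigma$. The theorem of Kret and Shin does not apply, because $\Sigma$ is irregular and has no Steinberg component. Boxer's congruences \cite{Bo} (see also \cite{GK}), followed by restriction to the superspecial locus as in \cite{Se,Gh}, move its Hecke eigenvalues to a definite inner form. There we show that forms which are Steinberg at $\ell$ are dense. The argument compares them, through the trace formula, with supercuspidal forms. It ends with the congruence of Fintzen and Shin \cite{FS}, and the types we use follow Beuzart-Plessis's appendix to that paper.

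The second task is to show that the $\GSpin$-valued Satake parameters of $\Sigma$ are related to those of $\pi$. By construction this is known only modulo the centre. We base change $\Sigma$ to $K$ and compare it with a second representation, built from $\pi$ and $\pi^c$ by a theta lift and an endoscopic transfer. Xu's description of global packets shows that the two differ by a single Hecke character.

\subsection*{Structure of the paper}
Section~1 fixes notation and states the main results that we quote. Sections~2 and 3 carry out the first task and Section~4 the second. Theorems~\ref{thm:A} and \ref{thm:B} are proved in Section~5.

\section{Notation and preliminaries}

We use the following conventions.
\begin{itemize}
\item Frobenius elements are geometric, and $\sim$ denotes conjugacy. We suppress $\iota$, and use the same letter for an algebraic Hecke character and its Galois character.
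\item $G_g=\GSp_{2g}$, with similitude character $\simil$. The central character of $\sigma$ is $\omega_\sigma$. Discrete and cuspidal representations are not required to be unitary.
\item $\pr\colon\GSpin_m\to\SO_m$ is the projection, with kernel $\Gm$, and $\std$ is its composite with $\SO_m\subset\GL_m$. The spinor norm is $\cN$. It is the squaring map on $\Gm$.
\item For unramified $\sigma_v$ we have $\cN(s(\sigma_v))=\omega_{\sigma_v}(\varpi_v)$. Twisting $\sigma_v$ by $\eta\circ\simil$ multiplies $s(\sigma_v)$ by $\eta(\varpi_v)$.
\end{itemize}

We use the coordinates $(s_0,s_1,\dots,s_g)$ on the maximal torus of $\GSpin_{2g+1}$ in which $\std$ has eigenvalues $s_1^{\pm1},\dots,s_g^{\pm1},1$ and
\[
\cN=s_0^2s_1\cdots s_g,\qquad\Tr\spin=s_0\prod_{i=1}^g(1+s_i).
\]
The $i$th sign change in the Weyl group replaces $(s_0,s_i)$ by $(s_0s_i,s_i^{-1})$. We regard $\GSpin_{4n+2}$ as a subgroup of $\GSpin_{4n+3}$.

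\begin{lemma}\label{lem:group}
Let $a,b\in\GSpin_{2n+1}$ be semisimple.
\begin{enumerate}[label=(\roman*)]
\item If $\Tr\spin(a)=0$ then $a\sim-a$.
\item If $y\in\GSpin_{4n+2}$ is conjugate to $j(a,b)$ in $\GSpin_{4n+3}$, then it is conjugate to $j(a,b)$ in $\GSpin_{4n+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Some coordinate $s_i$ with $i\ge1$ equals $-1$. Apply the $i$th sign change.

(ii) The two groups share a maximal torus, and the smaller Weyl group has index two in the larger. The nontrivial coset acts on semisimple classes of $\GSpin_{4n+2}$ as conjugation, in the Clifford algebra, by any non-isotropic vector. Now $\pr(a)$ fixes a non-isotropic vector, and that vector commutes with $j(a,b)$.
\end{proof}

Let $L$ be a number field. A \emph{generic parameter} is an isobaric sum $\tau$ of pairwise distinct self-dual cuspidal representations of orthogonal type, with trivial total central character. An automorphic representation $\sigma$ \emph{has parameter} $\tau$ if $\std s(\sigma_v)$ is the Satake parameter of $\tau_v$ for almost all $v$.

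\begin{theorem}\label{thm:arthur}
\begin{enumerate}[label=(\roman*)]
\item Automorphic representations of quasi-split symplectic and special orthogonal groups have isobaric weak transfers to general linear groups, compatibly with infinitesimal characters.
\item For every generic parameter $\tau$ of degree $2g+1$ there is a globally generic cuspidal representation of $\Sp_{2g}(\A_L)$ whose local parameters are those of $\tau$.
\item A cuspidal representation of $\Sp_{2g}(\A_L)$ occurs in the restriction of a cuspidal representation of $G_g(\A_L)$. The central character of the latter can be any Hecke character extending that of the former.
\end{enumerate}
\end{theorem}

See \cite[Thm.~1.5.2, Prop.~8.3.2]{Ar} for (i) and (ii), and \cite{LS} or \cite[\S1]{Xu} for (iii).

\begin{theorem}[Xu]\label{thm:xu}
\begin{enumerate}[label=(\roman*)]
\item If two discrete automorphic representations $\sigma,\sigma'$ of $G_g(\A_L)$ have the same generic parameter, there is a Hecke character $\eta$ with $s(\sigma'_v)\sim\eta(\varpi_v)s(\sigma_v)$ for almost all $v$.
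\item Let $\sigma_1,\sigma_2$ be discrete automorphic representations of $G_a(\A_L)$ and of the split group $\GSO_{2b}(\A_L)$. Suppose that they have generic parameters $\tau_1,\tau_2$ with no common constituent, and that $\tau_1$ is cuspidal. Then $G_{a+b}(\A_L)$ has a discrete automorphic representation whose Satake parameters are almost everywhere the images of $(s(\sigma_{1,v}),s(\sigma_{2,v}))$ under
\[
\GSpin_{2a+1}\times\GSpin_{2b}\to\GSpin_{2a+2b+1}.
\]
\end{enumerate}
\end{theorem}

Part (i) is contained in \cite[Thm.~1.1]{Xu} when $\omega_\sigma=\omega_{\sigma'}$. In general the two central characters agree on $\mu_2(\A_L)$, where they are determined by the parameter. Their ratio is therefore the square of a Hecke character, and a twist reduces us to that case. Part (ii) follows from \cite[Thms.~1.1, 1.2]{Xu}. The condition there, that one of the two parameters have no constituent ``of $\GL$-type'', holds because $\tau_1$ is cuspidal of odd degree.

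\begin{theorem}[\cite{GRS,CG}]\label{thm:theta}
Let $\sigma$ be a globally generic cuspidal representation of $G_n(\A_L)$ with cuspidal parameter. There is a cuspidal representation of the split group $\GSO_{2n+2}(\A_L)$ whose Satake parameters are almost everywhere the images of the $s(\sigma_v)$ in $\GSpin_{2n+2}$.
\end{theorem}

This is the similitude theta lift, as used in \cite{CG}. It is nonzero because $\sigma$ is generic. It is cuspidal by the tower property, since a nonzero lift to a smaller split orthogonal group would make the parameter of $\sigma$ non-cuspidal.

\section{Congruences on a definite inner form}\label{sec:density}

Fix $g\ge2$, an odd prime $\ell$, and an integer $N\ge3$ prime to $\ell$. Let $D$ be the quaternion algebra over $\Q$ ramified at $\ell$ and $\infty$. Let $I$ be the similitude group of the standard definite Hermitian form on $D^g$. It is an inner form of $G_g$, and we identify $I(\A_f^\ell)$ with $G_g(\A_f^\ell)$. Let $U^\ell$ be the principal congruence subgroup of level $N$. Let $S$ be the set of primes dividing $2N\ell$, and let $\cH$ be the spherical Hecke algebra over $\Z_\ell$ away from $S$. Put
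\[
J=I(\Q_\ell),\qquad Y=I(\Q)\backslash I(\A_f)/U^\ell .
\]
Every compact open subgroup $U\subset J$ acts freely on $Y$, with finitely many orbits. Write $M(U,R)$ for the $R$-valued functions on $Y/U$. Let $\T$ be the inverse limit, over $U$ and $m$, of the images of $\cH$ in $\operatorname{End}M(U,\Z/\ell^m)$. This is a compact metrizable ring in which the image of $\cH$ is dense.

For an irreducible algebraic representation $V$ of $I$ over $\lql$, let $\cA(V)$ be the space of smooth functions $F\colon I(\A_f)/U^\ell\to V$ with $F(\gamma x)=\gamma F(x)$ for $\gamma\in I(\Q)$. This is an admissible representation of $J$. It is the direct sum of the $U^\ell$-invariants in the automorphic representations of the corresponding weight. The substitution $F(x)\mapsto x_\ell^{-1}F(x)$ shows that the action of $\cH$ on each $\cA(V)^U$ extends continuously to $\T$.

Call a character $x\colon\T\to\lql$ \emph{special} if it comes from an automorphic representation in some $\cA(V)$ whose component at $\ell$ is an unramified twist of the Steinberg or the trivial representation. Let $\mathfrak n\subset\T$ be the intersection of the kernels of the special characters.

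\begin{proposition}\label{prop:density}
We have $\mathfrak n=0$.
\end{proposition}

The proof takes up the rest of this section. Let $Z=\Q_\ell^\times$ be the centre of $J$, and put $J^0=\ker|\simil|$. We use Haar measures which give compact open subgroups rational volume. A semisimple $\gamma\in J$ is \emph{elliptic} if it lies in a maximal torus which is compact modulo $Z$. For such $\gamma$ we define the orbital integral $O_\gamma$ using the Euler--Poincar\'e measure on $J_\gamma/Z$. This measure has total mass one when $\gamma$ is regular.

Let $f_0$ be the product of $1_{J^0}$ with Kottwitz's Euler--Poincar\'e function on $J/Z$. By \cite[\S2, Thms.~2, 2$'$]{Ko2} it has the following properties.
\begin{enumerate}[label=(EP\arabic*)]
\item It is a finite $\Q$-linear combination of functions $\epsilon_P1_P/\vol(P)$, with $P$ a compact open subgroup and $\epsilon_P\colon P\to\{\pm1\}$ a character.
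\item For semisimple $\gamma$, the integral $O_\gamma(f_0)$ is $1$ if $\gamma$ is an elliptic element of $J^0$, and $0$ otherwise.
\item Its trace on an irreducible essentially unitary representation vanishes, unless that representation is an unramified twist of the Steinberg or the trivial representation.
\end{enumerate}
Let $\kappa$ be the map from $J$ to the adjoint quotient of $I$. Let $C$ be the image under $\kappa$ of the elliptic elements of $J^0$. There are finitely many conjugacy classes of elliptic tori $T$, and each $T\cap J^0$ is compact, so $C$ is compact.

We say that a $\overline\Q$-valued $f\in C_c^\infty(J^0)$ is \emph{stably cuspidal} if its regular orbital integrals vanish off the elliptic set and are constant on stable conjugacy classes. Orbital integrals of such a function are in general unbounded near singular elements, as complex numbers. The next lemma says that $\ell$-adically they are continuous. Here it matters that the coefficient prime is also the residue characteristic of $J$.

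\begin{lemma}\label{lem:cont}
If $f$ is stably cuspidal, there is a function $\varphi\colon C\to\lql$, continuous for the $\ell$-adic topology on the target, such that $O_\gamma(f)=\varphi(\kappa(\gamma))$ for all elliptic $\gamma\in J^0$. At all other semisimple $\gamma$ we have $O_\gamma(f)=0$.
\end{lemma}

\begin{proof}
Choose a compact open subgroup $U$ under which $f$ is conjugation invariant. For regular elliptic $\gamma$, the integral $O_\gamma(f)$ is $\vol(UZ/Z)$ times a finite sum of values of $f$. These integrals are therefore $\ell$-adically bounded.

Let $T$ be an elliptic torus and $\gamma_0\in T\cap J^0$. By the Shalika germ expansion and the homogeneity of germs \cite{HC}, there is a lattice $\fL\subset\operatorname{Lie}T$ such that, for all $X\in\fL$ with $\gamma_0\exp X$ regular and all $k\ge0$,
\begin{equation}\label{eq:germ}
O_{\gamma_0\exp(\ell^{2k}X)}(f)=c\,O_{\gamma_0}(f)+\sum_{d=1}^{\dim J}\ell^{kd}\,b_d(X).
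\end{equation}
Here $b_d$ collects the unipotent classes of dimension $d$ in $J_{\gamma_0}$, and the constant $c$ is independent of $f$. Applying \eqref{eq:germ} to $f_0$ gives $c=1$. Take $k=1,\dots,\dim J$ and invert a Vandermonde matrix. We find that the $b_d(X)$ are algebraic and $\ell$-adically bounded, uniformly in $X$. Hence $O_\gamma(f)\to O_{\gamma_0}(f)$ in $\lql$ as $\gamma\to\gamma_0$ through regular elements of $T$. Regular elements are dense, so $\gamma\mapsto O_\gamma(f)$ is continuous on $T\cap J^0$.

Suppose that $\gamma_0,\gamma_0'\in J^0$ are elliptic and $\kappa(\gamma_0)=\kappa(\gamma_0')$. Their centralizers are inner forms of each other, and elliptic tori transfer between inner forms \cite[\S10]{Ko1}. So $\gamma_0$ and $\gamma_0'$ are limits, inside two elliptic tori, of stably conjugate regular elements. Thus $O_{\gamma_0}(f)=O_{\gamma_0'}(f)$, and $\varphi$ is well defined. It is continuous because $C$ is a topological quotient of a finite disjoint union of the compact groups $T\cap J^0$.

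Finally, if $\gamma_0$ is not elliptic, then neither is any regular element near it. All nearby regular orbital integrals of $f$ vanish, so $O_{\gamma_0}(f)=0$ by the linear independence of germs.
\end{proof}

\begin{lemma}\label{lem:trace}
If $t\in\mathfrak n$ and $f$ is stably cuspidal, then $\Tr(t\otimes f\mid\cA(\mathbf 1))=0$.
\end{lemma}

\begin{proof}
For $h\in\cH$ and any $f'\in C_c^\infty(J)$, the trace formula for $I$ is a finite sum over conjugacy classes of $I(\Q)$,
\begin{equation}\label{eq:TF}
\Tr(h\otimes f'\mid\cA(V))=\sum_\gamma a_\gamma(h)\,O_\gamma(f')\,\Tr V(\gamma),
\end{equation}
with $a_\gamma(h)$ independent of $f'$ and $V$. Define a finitely supported measure on $C$ by
\[
\mu_h(\varphi)=\sum_\gamma a_\gamma(h)\,O_\gamma(f_0)\,\varphi(\kappa(\gamma)).
\]
We claim that $|\mu_h(\varphi)|_\ell\le B\sup|\varphi|_\ell$, with $B$ independent of $h$ and $\varphi$.

Since $\mu_h$ has finite support, we may assume that $\varphi$ is a locally constant function on the whole adjoint quotient. Then $\mu_h(\varphi)$ is the trace of $h\otimes(\varphi\circ\kappa)f_0$ on $\cA(\mathbf 1)$. Let $P$ be one of the groups in (EP1). As $P$ acts freely on $Y$, we can write $\cA(\mathbf 1)=C^\infty(P)^{\oplus r}$, and $h$ acts by a matrix whose entries are finite $\Z_\ell$-linear combinations of left translations. Let $\Phi$ be a locally constant class function on $P$. The trace on $C^\infty(P)$ of a left translation, composed with right convolution by $\Phi/\vol(P)$, is a value of $\Phi$. Taking $\Phi=(\varphi\circ\kappa)\epsilon_P$ proves the claim.

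Choose $h_i\in\cH$ converging to $t$. Regard $\Tr V$ as a function on $C$. By \eqref{eq:TF}, (EP3) and the definition of $\mathfrak n$,
\[
\lim_i\mu_{h_i}(\Tr V)=\Tr(t\otimes f_0\mid\cA(V))=0 .
\]
The functions $\Tr V$ span the regular functions on the adjoint quotient. These are uniformly dense in the continuous functions on $C$, by the non-archimedean Stone--Weierstrass theorem. The uniform bound now gives $\mu_{h_i}(\varphi)\to0$ for every continuous $\varphi$. For the function $\varphi$ of Lemma~\ref{lem:cont}, equation \eqref{eq:TF} and (EP2) give $\mu_{h_i}(\varphi)=\Tr(h_i\otimes f\mid\cA(\mathbf 1))$.
\end{proof}

Fix a non-degenerate invariant form $\langle\ ,\ \rangle$ on $\mathfrak j=\operatorname{Lie}J$, and a character $e$ of $\Q_\ell$ with kernel $\Z_\ell$. Let $\fL\subset\mathfrak j$ be a lattice with dual lattice $\fL^\perp$, and let $X\in\mathfrak j$. By the Campbell--Hausdorff formula, for all large $k$ the set $U_k(\fL)=\exp(\ell^k\fL^\perp)$ is a compact open subgroup, and
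\[
\theta_{X,k}(\exp W)=e(\ell^{-k}\langle X,W\rangle)
\]
is a character of it. The character depends only on $X+\fL$.

\begin{lemma}\label{lem:type}
Suppose that $X+\fL$ consists of regular elliptic elements. For all large $k$, the ideal $\mathfrak n$ kills the subspace of $\cA(\mathbf 1)$ on which $U_k(\fL)$ acts by $\theta_{X,k}$.
\end{lemma}

\begin{proof}
We first find a $\Q$-valued function $\beta\ge0$ in $C_c^\infty(\mathfrak j)$ which is supported on regular elliptic elements, is positive on $X+\fL$, and has orbital integrals constant on stable classes. By compactness it is enough to make $\beta$ positive at one given regular elliptic element $X_1$. Let $X_1,\dots,X_r$ represent the conjugacy classes in its stable class. Let $N_i$ be a small compact open neighbourhood of $X_i$ which meets none of the other $r-1$ classes. Regular orbital integrals are locally constant. So we may take $\sum_iO_{X_i}(1_{N_i})^{-1}1_{N_i}$, cut off to the preimage of a small neighbourhood of the image of $X_1$ in the adjoint quotient of $\mathfrak j$.

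Choose a lattice $\fL'\subset\fL$ under which $\beta$ is translation invariant. For large $k$ put
\[
f=\sum_{X'\in\mathfrak j/\fL'}\beta(X')\,e_{X'},
\]
where $e_{X'}$ is the idempotent attached to the character $\theta_{X',k}$ of $U_k(\fL')$. Then $f\circ\exp$ is a constant multiple of the Fourier transform of $W\mapsto\beta(\ell^kW)$. The Fourier transform commutes with constant terms, so the non-elliptic regular orbital integrals of $f$ vanish. It also preserves stable distributions \cite{Wa}. Apply this to the distribution given by the orbital integrals of $\beta(\ell^k\,\cdot\,)$. Its Fourier transform is given on the elliptic set by the orbital integrals of $f\circ\exp$, up to a constant \cite{HC}. We conclude that $f$ is stably cuspidal.

The ring $\T$ acts semisimply on the finite-dimensional spaces $e_{X'}\cA(\mathbf 1)$. Let $m_{X'}(x)$ be the multiplicity of a character $x$. For $t\in\mathfrak n$ and every $t'\in\T$, Lemma~\ref{lem:trace} gives
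\[
\sum_x x(t)\,x(t')\sum_{X'}\beta(X')\,m_{X'}(x)=0 .
\]
Characters are linearly independent and $\beta\ge0$. So $t$ kills $e_{X'}\cA(\mathbf 1)$ whenever $\beta(X')>0$. The characters $\theta_{X',k}$ with $X'\in(X+\fL)/\fL'$ are $[U_k(\fL'):U_k(\fL)]$ distinct extensions of $\theta_{X,k}$. Their eigenspaces therefore span the subspace in the statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
We follow \cite{FS}. Choose a regular elliptic $X$, a lattice $\fL_0$ containing it, and $c\ge0$ such that $X+\ell^c\fL_0$ consists of regular elliptic elements. Let $m>c$ and $\fL=\ell^m\fL_0$. If $0<a<\ell^m$ and $v_\ell(a)<m-c$, then $aX+\fL\subset a(X+\ell^c\fL_0)$. So for all large $k$, writing $U=U_k(\fL)$ and $\theta=\theta_{X,k}$, Lemma~\ref{lem:type} shows that $\mathfrak n$ kills the $\theta^a$-eigenspace of $U$ for every such $a$.

Put
\[
R=\Z_\ell[z]\Big/\Big(\frac{z^{\ell^m}-1}{z^{\ell^c}-1}\Big).
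\]
The values of $\theta$ lie in $\mu_{\ell^m}$, which we identify with the subgroup of $R^\times$ generated by $z$. Let $M$ be the module of functions $F\colon Y\to R$ with $F(yu)=\theta(u)F(y)$ for $u\in U$. It is finite free over $R$, since $U$ acts freely. The ring $R$ is reduced and flat over $\Z_\ell$, and its homomorphisms to $\lql$ carry $\theta$ to the characters $\theta^a$ above. Hence $\mathfrak n$ kills $M$. It then kills
\[
M/(z-1)M=M(U,\Z/\ell^{m-c}).
\]
As $m$, and then $k$, can be taken arbitrarily large, $\mathfrak n=0$.
\end{proof}

\section{Galois representations for limits of discrete series}

We keep the notation of Section~\ref{sec:density} and write $\hat G=\GSpin_{2g+1}$. A character $x\colon\cH\to\lql$ has a Satake parameter at each $q\notin S$. Let $s_q(x)$ be this parameter multiplied by $q^{-g(g+1)/4}$. With this twist the Satake isomorphism is rational. Thus each $\phi\in\Q_\ell[\hat G]^{\hat G}$ gives an element $h_{q,\phi}\in\cH[1/\ell]$ with $x(h_{q,\phi})=\phi(s_q(x))$ for all $x$. For $\phi=\Tr\spin$ this element is $q^{-g(g+1)/2}T(q)$, which lies in $\cH$.

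We say that $x$ is \emph{Galois} if there is a continuous semisimple $\rho_x\colon\Gamma_\Q\to\hat G(\lql)$, unramified outside $S$, with $\rho_x(\Frob_q)_{\rm ss}\sim s_q(x)$ for all $q\notin S$.

\begin{theorem}[Kret--Shin]\label{thm:KS}
Special characters are Galois.
\end{theorem}

Indeed, a representation of $I(\A)$ which is an unramified twist of the Steinberg representation at $\ell$ transfers to a cohomological cuspidal representation of $G_g(\A)$, with a twisted Steinberg component and the same components outside $S$ \cite[Prop.~6.3]{KS1}. Then \cite[Thm.~A]{KS1} applies. If the component at $\ell$ is one-dimensional, the automorphic representation is one-dimensional by strong approximation, and class field theory gives $\rho_x$ with values in a torus.

\begin{proposition}\label{prop:glue}
Every continuous character $x_0\colon\T\to\lql$ is Galois.
\end{proposition}

\begin{proof}
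By Proposition~\ref{prop:density}, the compact ring $\T$ is a closed subring of $\prod_x\lql$, where $x$ runs over the special characters. Let $\Gamma$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. The continuous function
\[
\mathsf t(\gamma)=(\Tr\spin\rho_x(\gamma))_x
\]
sends Frobenius elements into $\T$. By Chebotarev's theorem it sends all of $\Gamma$ into $\T$.

Let $B\subset\prod_x\lql$ be the $\T[1/\ell]$-algebra generated by the elements
\[
\Theta(\phi)(\gamma_1,\dots,\gamma_r)=\big(\phi(\rho_x(\gamma_1),\dots,\rho_x(\gamma_r))\big)_x,
\qquad r\ge1,\ \phi\in\Q_\ell[\hat G^r]^{\hat G},\ \gamma_i\in\Gamma .
\]
The spin representation is faithful. By theorems of Vinberg \cite{Vi} and Procesi \cite{Pr}, the ring $\Q_\ell[\hat G^r]^{\hat G}$ is therefore finite over the subring generated by the spin traces of words in the variables and their inverses. So $B$ is integral over $\T[1/\ell]$, and $x_0$ extends to a homomorphism $B\to\lql$.

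The image of $\Theta$ is a $\hat G$-pseudocharacter over $\lql$. It comes from a semisimple homomorphism $\rho\colon\Gamma\to\hat G(\lql)$ by \cite[\S11]{Laf} or \cite[Thm.~4.5]{BHKT}. The representation $\spin\circ\rho$ is semisimple and has continuous trace $x_0\circ\mathsf t$. Hence it is continuous, and so is $\rho$. Finally $\Theta(\phi)(\Frob_q)=h_{q,\phi}$ for $r=1$, which gives $\rho(\Frob_q)_{\rm ss}\sim s_q(x_0)$.
\end{proof}

\begin{proposition}\label{prop:NLDS}
Let $\Sigma$ be an $L$-algebraic cuspidal representation of $G_g(\A_\Q)$, unramified at the odd prime $\ell$. Suppose that $\Sigma_\infty|_{\Sp_{2g}(\R)}$ contains a non-degenerate limit of discrete series. Then there is a continuous semisimple $\rho_\Sigma\colon\Gamma_\Q\to\GSpin_{2g+1}(\lql)$, unramified almost everywhere, with $\rho_\Sigma(\Frob_q)_{\rm ss}\sim s(\Sigma_q)$ for almost all $q$.
\end{proposition}

\begin{proof}
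Choose $N$ such that $\Sigma$ has a nonzero vector of level $N$. Let $x$ be the character of $\cH$ attached to the $C$-algebraic representation $\Sigma\otimes|\simil|^{-g(g+1)/4}$. Then $s_q(x)=s(\Sigma_q)$. By Proposition~\ref{prop:glue} it is enough to show that $x$ extends continuously to $\T$.

Let $X/\Z_\ell$ be the Siegel variety of level $N$, with a smooth toroidal compactification $\overline X$ and Hodge line bundle $\omega$. By \cite[\S3]{Ha}, the character $x$ occurs in $H^i(\overline X,\cV^{\rm sub})\otimes\lql$ for some $i$ and some automorphic vector bundle $\cV$. An element $h\in\cH$ which kills $H^i(\overline X,\cV^{\rm sub}/\ell^m)$ thus satisfies $x(h)\in\ell^m\overline\Z_\ell$.

The main theorem of \cite{Bo} says that $H^i(\overline X,\cV^{\rm sub}/\ell^m)$ is a Hecke equivariant subquotient of $H^0(\overline X,\cV^{\rm sub}\otimes\omega^k)$ for some $k$. Being finite, it is a subquotient of
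\[
H=H^0(\overline X,\cV^{\rm sub}\otimes\omega^k)/\ell^{m'}
\]
for some $m'$. It remains to show that the action of $\cH$ on $H$ factors through a finite discrete quotient of $\T$.

Let $W=W(\overline{\mathbb F}_\ell)$. Every connected component of the smooth scheme $X_{W/\ell^{m'}}$ contains a superspecial point. So $H$ embeds in the sections of $\cV\otimes\omega^k$ on the formal completion along the superspecial locus. As $H$ is finite, a finite infinitesimal neighbourhood suffices. The superspecial locus is Hecke equivariantly identified with $Y/U_0$, where $U_0\subset J$ is the group of similitudes of the polarized superspecial $\ell$-divisible group \cite{Gh}. By the Serre--Tate theorem, the sections on that neighbourhood are the $U_0$-equivariant functions from $Y$ to a $W/\ell^{m'}$-module $E$ of finite length, on which $U_0$ acts continuously. Some open $U\subset U_0$ acts trivially on $E$. Thus $H$ embeds Hecke equivariantly in $M(U,E)=M(U,\Z/\ell^{m'})\otimes E$, as required.
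\end{proof}

\section{Automorphic induction for general symplectic groups}

Let $\pi$ satisfy (L-reg) and (cusp). Throughout this section we assume that $\Pi\not\simeq\Pi^c$, and we put $g=2n+1$. Then $\AI(\Pi)$ is a self-dual cuspidal representation of $\GL_{4n+2}(\A_\Q)$ \cite[Ch.~3]{AC}. Its central character is $\chi_K^{2n+1}=\chi_K\ne1$, so it is of orthogonal type. We obtain generic parameters of degree $2g+1$ over $\Q$ and over $K$,
\[
\tau=\AI(\Pi)\boxplus\chi_K,\qquad\tau_K=\Pi\boxplus\Pi^c\boxplus\mathbf 1 .
\]

\begin{proposition}\label{prop:Sigma}
There is an $L$-algebraic cuspidal representation $\Sigma$ of $G_g(\A_\Q)$ with parameter $\tau$ such that
\begin{enumerate}[label=(\roman*)]
\item $\Sigma_\infty|_{\Sp_{2g}(\R)}$ contains a non-degenerate limit of discrete series;
\item $\omega_\Sigma$ and $\omega_\pi|_{\A_\Q^\times}$ differ by a character of finite order.
\end{enumerate}
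\end{proposition}

\begin{proof}
The representation $\Pi$ is regular algebraic, cuspidal and self-dual. By Clozel's purity lemma \cite[Lem.~4.9]{Cl}, the parameter of $\Pi_\infty$ is
\[
\mathbf 1\oplus\bigoplus_{i=1}^n\big((z/\bar z)^{a_i}\oplus(z/\bar z)^{-a_i}\big),
\qquad a_1>\dots>a_n>0,\quad a_i\in\Z .
\]
Put $I_a=\operatorname{Ind}_{W_\C}^{W_\R}(z/\bar z)^a$, so that $I_0=\mathbf 1\oplus\mathrm{sgn}$. Since $g$ is odd, the parameter of $\tau_\infty$ is
\[
\bigoplus_{i=1}^gI_{\Lambda_i}\oplus\mathrm{sgn}^g,\qquad\Lambda=(a_1,a_1,\dots,a_n,a_n,0).
\]
This is the parameter of the packet of limits of discrete series of $\Sp_{2g}(\R)$ with infinitesimal character $\Lambda$ \cite{Sh}. Its generic members correspond to the chambers in which all simple roots are noncompact \cite{Vo}. In such a chamber number the simple roots $\alpha_1,\dots,\alpha_g$, with $\alpha_g$ long. The roots orthogonal to $\Lambda$ are exactly $\pm\alpha_1,\pm\alpha_3,\dots,\pm\alpha_{2n+1}$. None of them is compact, so the generic members are non-degenerate.

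Let $\Sigma^\flat$ be the generic cuspidal representation of $\Sp_{2g}(\A_\Q)$ given by Theorem~\ref{thm:arthur}(ii). The group $\mu_2(\A_\Q)/\mu_2(\Q)$ embeds in $\A_\Q^\times/\Q^\times\R_{>0}=\hat\Z^\times$. So a finite order twist of $\omega_\pi|_{\A_\Q^\times}$ extends the central character of $\Sigma^\flat$. Theorem~\ref{thm:arthur}(iii) now gives $\Sigma$ satisfying (i) and (ii).

Write the parameter of $\pi_\infty$ as $z\mapsto z^\lambda\bar z^\mu$. By (L-reg) the cocharacters $\lambda$ and $\mu$ are integral. Up to the Weyl group, the infinitesimal character of $\Sigma_\infty$ has the same image under $\pr$ as $j(\lambda,\mu)$. By (ii) it also has the same image under $\cN$. The two are therefore equal, and $\Sigma$ is $L$-algebraic.
\end{proof}

\begin{proposition}\label{prop:BC}
There is a discrete automorphic representation $\Sigma_K$ of $G_g(\A_K)$ such that $s(\Sigma_{K,w})\sim s(\Sigma_q)^{[K_w:\Q_q]}$ for almost all $q$ and all $w\mid q$.
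\end{proposition}

\begin{proof}
Write $G=G_g$. After twisting by a power of $|\simil|$, we may assume that $\omega_\Sigma$ is trivial on $\R_{>0}$. Let $S'$ be a sufficiently large finite set of places of $\Q$, containing $\infty$ and the places where $K$ or $\Sigma$ ramifies. Let $\mathbf s$ be the datum consisting of the classes $s(\Sigma_q)^{[K_w:\Q_q]}$ for $q\notin S'$ and the base change of the infinitesimal character of $\Sigma_\infty$. Under $\std$ these classes become the Satake parameters of $\tau_K$.

Consider $\operatorname{Res}_{K/\Q}G$, twisted by the Galois involution. The stabilization of its twisted trace formula \cite[X.8]{MW} gives
\begin{equation}\label{eq:stab}
I^{\rm tw}_{{\rm disc},\mathbf s}(f)=\sum_{G'}i(G')\,S^{G'}_{{\rm disc},\mathbf s}(f^{G'}),\qquad i(G')>0 .
\end{equation}
Here $f$ is a test function at $S'$. On the right, the subscript selects the Satake parameters and infinitesimal characters which transfer to $\mathbf s$. For base change the groups $G'$ are the ordinary elliptic endoscopic groups of $G$; see \cite{Lab}. The derived group of $\hat G$ is simply connected and its centre is connected, so all $G'$ are split. Those other than $G$ are the groups $\mathrm G(\Sp_{2a}\times\SO_{2b})$ with $a+b=g$ and $b\ge2$.

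\smallskip\noindent\emph{Only the discrete spectrum of $G$ contributes.} By the inductive definition of $S_{\rm disc}$, every other term on the right of \eqref{eq:stab} comes from an automorphic representation of a proper Levi subgroup of $G$, or of a group reached from some $G'\ne G$ by passing repeatedly to endoscopic groups and Levi subgroups. By Theorem~\ref{thm:arthur}(i), the standard transfer of such a term is an isobaric sum $\tau_1\boxplus\tau_2$, where $\tau_2$ has positive even degree and trivial central character. For a Levi subgroup, $\tau_2$ has the form $\sigma\boxplus\sigma^\vee$. For $G'$, it comes from the split factor $\SO_{2b}$.

The base change of $\tau_1\boxplus\tau_2$ to $K$ would be $\tau_K$. By \cite[Ch.~3]{AC} this forces $\tau_1\boxplus\tau_2$ to be $\AI(\Pi)\boxplus\mathbf 1$ or $\AI(\Pi)\boxplus\chi_K$. Then $\tau_2=\AI(\Pi)$, whose central character is nontrivial. So no such term occurs.

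The right side of \eqref{eq:stab} is thus $i(G)\,\mathcal D(f^G)$, where
\[
\mathcal D=\sum_\sigma m(\sigma)\Tr\sigma_{S'}
\]
is a stable distribution. The sum runs over the discrete representations of $G(\A_\Q)$ which are unramified outside $S'$ and give rise to $\mathbf s$. One of them is $\Sigma$.

\smallskip\noindent\emph{The right side is nonzero.} Every element of $G(\Q_v)$ close to $1$ is a square, hence a norm from $K\otimes\Q_v$. At the finite places $v\in S'$ choose compact open subgroups $U_v$ which consist of such elements and fix a nonzero vector of $\Sigma_v$. The functions $1_{U_v}$ are transfers \cite[\S3.3]{Lab}.

The distribution $\mathcal D(\,\cdot\otimes\prod_v1_{U_v})$ on $G(\R)$ is a nonempty finite sum of irreducible unitary characters with positive coefficients. It is nonzero on every neighbourhood of $1$, as one sees by testing it on functions $\phi*\phi^*$. It is given by a locally integrable function. So it is nonzero on some function supported on regular elements close to $1$, and such a function is a transfer. The spectral transfer of a finite stable sum of characters is a finite sum of twisted characters \cite[IV.3]{MW}. It is continuous, so it is also nonzero on some test function which is finite under a maximal compact subgroup.

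\smallskip
It follows that $I^{\rm tw}_{{\rm disc},\mathbf s}\ne0$. So there is a Levi subgroup $M$ of $G_K$, and a discrete representation of $M(\A_K)$, which gives the Satake parameters in $\mathbf s$. If $M$ were proper, $\tau_K$ would contain a sum $\sigma\boxplus\sigma^\vee$. This is impossible, because $\Pi,\Pi^c,\mathbf 1$ are self-dual and distinct. Hence $M=G_K$.
\end{proof}

\begin{proposition}\label{prop:compare}
There is a Hecke character $\eta$ of $K$ of finite order such that, for almost all $q$ and all $w\mid q$,
\[
s(\Sigma_q)^{[K_w:\Q_q]}\sim\eta(\varpi_w)\,j\big(s(\pi_w),s(\pi_{\bar w})\big)\quad\text{in }\GSpin_{4n+3}.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:arthur}(ii) and (iii) there is a globally generic cuspidal representation $\pi'$ of $G_n(\A_K)$ with parameter $\Pi^c$. By Theorem~\ref{thm:xu}(i), applied to $\pi'$ and $\pi^c$, we may twist $\pi'$ so that $s(\pi'_w)\sim s(\pi_{\bar w})$ for almost all $w$. Theorem~\ref{thm:theta} lifts $\pi'$ to a cuspidal representation of $\GSO_{2n+2}(\A_K)$ with parameter $\Pi^c\boxplus\mathbf 1$.

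Apply Theorem~\ref{thm:xu}(ii) to $\pi$ and this lift. We obtain a discrete representation of $G_g(\A_K)$ whose Satake parameter is $j(s(\pi_w),s(\pi_{\bar w}))$ for almost all $w$. It has the same generic parameter $\tau_K$ as $\Sigma_K$. So Theorem~\ref{thm:xu}(i) and Proposition~\ref{prop:BC} give the stated relation for some Hecke character $\eta$.

Taking spinor norms gives $\omega_\Sigma\circ N_{K/\Q}=\eta^2\,\omega_\pi\omega_\pi^c$. We also have $\omega_\pi\omega_\pi^c=(\omega_\pi|_{\A_\Q^\times})\circ N_{K/\Q}$. By Proposition~\ref{prop:Sigma}(ii), $\eta$ has finite order.
\end{proof}

\section{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\textbf{The case $\Pi\not\simeq\Pi^c$.} Take $\Sigma$ and $\eta$ from Propositions~\ref{prop:Sigma} and \ref{prop:compare}. They do not depend on $\ell$. Let $\ell$ be any odd prime at which $\Sigma$ is unramified, and let $\rho_\Sigma$ be given by Proposition~\ref{prop:NLDS}. Put
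\[
\rho=\eta^{-1}\cdot\rho_\Sigma|_{\Gamma_K}\colon\Gamma_K\to\GSpin_{4n+3}(\lql).
\]
This is semisimple, and $\rho(\Frob_w)_{\rm ss}\sim j(s(\pi_w),s(\pi_{\bar w}))$ in $\GSpin_{4n+3}$ for almost all $w$. By Chebotarev's theorem,
\[
\std\circ\rho\simeq r_\Pi\oplus r_\Pi^c\oplus\mathbf 1 .
\]
The invariants of a semisimple orthogonal representation form a non-degenerate subspace. So $\pr\circ\rho$ fixes a non-isotropic vector, and after conjugation $\rho$ takes values in $\GSpin_{4n+2}$. By Lemma~\ref{lem:group}(ii) the conjugacy at $w$ holds in this smaller group. We take $\rho_{\pi,\pi^c}=\rho$.

\smallskip\noindent\textbf{The case $\Pi\simeq\Pi^c$.} Here $\Pi$ is the base change of a regular algebraic cuspidal representation $\Pi_0$ over $\Q$, and $\Pi_0^\vee$ is $\Pi_0$ or $\Pi_0\otimes\chi_K$. In the second case, comparing central characters would make $\chi_K$ a square, which it is not at the real place. So $\Pi_0$ is self-dual, and $r_\Pi$ is orthogonal by \cite[Cor.~1.3]{BC}. We regard it as taking values in $\SO_{2n+1}$.

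By Theorem~\ref{thm:xu}(i) there is a Hecke character $\eta$ with $s(\pi_{\bar w})\sim\eta(\varpi_w)s(\pi_w)$ for almost all $w$. The representations $\pi^c$ and $\pi\otimes(\eta\circ\simil)$ have the same central character and the same parameter, hence the same infinitesimal character. As $\pi$ and $\pi^c$ are $L$-algebraic, $\eta$ is algebraic.

Since $j(-1,-1)=1$, there is a homomorphism $\delta\colon\SO_{2n+1}\times\Gm\to\GSpin_{4n+2}$ with $j(a,a)=\delta(\pr(a),\cN(a))$. We take $\rho_{\pi,\pi^c}=\eta\cdot\delta(r_\Pi,\omega_\pi)$.

\smallskip
In both cases, composing with a half-spin representation gives the representation of dimension $4^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The projections of $j(\tilde r,\tilde r^c)$ and $\rho_{\pi,\pi^c}$ to $\SO_{4n+2}$ are both isomorphic to $r_\Pi\oplus r_\Pi^c$ as linear representations. They are therefore conjugate under $\mathrm O_{4n+2}$. The element $(-1,1)\in\mathrm O_{2n+1}\times\mathrm O_{2n+1}$ has determinant $-1$ and centralizes the first projection. So the two are conjugate under $\SO_{4n+2}$. After conjugation we get
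\[
j(\tilde r,\tilde r^c)=\psi\cdot\rho_{\pi,\pi^c}
\]
for a continuous character $\psi$.

Semisimple classes in $\SO_{2n+1}$ are determined by their characteristic polynomials. So for almost all $w\ne\bar w$ there are scalars $\varepsilon,\varepsilon'$ satisfying the first two relations of the theorem. Put $y=j(s(\pi_w),s(\pi_{\bar w}))$ and $z=\varepsilon\varepsilon'\psi(\Frob_w)^{-1}$. Theorem~\ref{thm:A} gives $zy\sim y$, and taking spinor norms gives $z=\pm1$. If $z=1$ we are done.

If $z=-1$, then $y$ has trace zero in a half-spin representation. That is,
\[
\Tr\spin s(\pi_w)\cdot\Tr\spin s(\pi_{\bar w})=0 .
\]
By Lemma~\ref{lem:group}(i), one of $s(\pi_w)$ and $s(\pi_{\bar w})$ is conjugate to its negative. We may then change the sign of $\varepsilon$ or of $\varepsilon'$ accordingly, which makes $z=1$.
\end{proof}

\end{document}
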